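\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Col}{Col}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\TSym}{TSym}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\res}{res}
\newcommand{\QQ}{\mathbf Q}\newcommand{\ZZ}{\mathbf Z}
\newcommand{\Qp}{\QQ_p}\newcommand{\Zp}{\ZZ_p}\newcommand{\Cp}{\mathbf C_p}
\newcommand{\hO}{\widehat{\mathcal O}}\newcommand{\hI}{\widehat{\mathcal I}}
\newcommand{\cL}{\mathcal L}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
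\newcommand{\cV}{\mathcal V}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\fn}{\mathfrak n}\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\hot}{\mathbin{\widehat\otimes}}\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\bz}{\mathbf z}\newcommand{\bj}{\mathbf j}\newcommand{\bt}{\mathbf t}
\newcommand{\bd}{\mathbf d}\newcommand{\bT}{\mathbf T}\newcommand{\bL}{\mathbf L}
\newcommand{\II}{\mathbb I}\newcommand{\DD}{\mathbb D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{An explicit reciprocity law and the Bloch--Kato conjecture for $\GSp_4\times\GL_2$ in region $(D)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We relate the Euler system for $\GSp_4\times\GL_2$ to the $p$-adic $L$-function for the middle range of weights, region $(D)$. Such a reciprocity law was conjectured by Loeffler and Rivero; we prove it up to a period. Under ordinarity and big image hypotheses, we deduce the Bloch--Kato conjecture in analytic rank $0$ in this region, and one divisibility in the Iwasawa main conjecture. The proof computes the dual exponential at critical points directly in pro-\'etale cohomology, and needs no integral models at $p$.
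\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a Siegel eigenform of genus $2$ and weight $(k_1,k_2)$, and an elliptic newform of weight $\ell$. Write $\pi$ and $\sigma$ for their automorphic representations, and $V=V_\pi\otimes V_\sigma$ for the tensor product of their $p$-adic Galois representations. Then
\[ L(V,j)=L(\pi\times\sigma,s),\qquad s=j-\tfrac{k_1+k_2+\ell-4}{2}, \]
and $j$ and $s$ will always be related in this way. The critical values fall into three regions, labelled $(A)$, $(D)$ and $(F)$ in \cite{LR1}. The middle one, $(D)$, is
\begin{equation}\label{eq:D}
k_1-k_2+3\le\ell\le k_1+k_2-3,\qquad \max(k_1,\ell)\le j\le\min(k_2+\ell-3,\,k_1+k_2-3).
\end{equation}
For a Siegel form of scalar weight $k$ it covers $3\le \ell\le 2k-3$, while region $(F)$ allows only $\ell=1$.

The Bloch--Kato conjecture predicts that $H^1_f(\QQ,V(j))=0$ if $j$ is critical and $L(V,j)\neq0$. Hsu, Jin and Sakamoto \cite{HJS} constructed an Euler system for $V^*$, whose classes are motivic in a non-critical region $(E)$ adjacent to both $(D)$ and $(F)$. Loeffler and Zerbes \cite{LZ21} related it to the $L$-values in $(F)$. Loeffler and Rivero constructed a $p$-adic $L$-function along one edge of $(D)$ and conjectured the corresponding reciprocity law \cite[Conjecture 6.3]{LR2}. They point out that the syntomic method used for $(F)$ would require semistable models which are not available. We prove the law by a different method.

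\subsection*{The main results}

Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Qp$, with maximal ideal $\mathfrak m$, and let $T$ be a Galois-stable $\cO$-lattice in $V^*(1)$. The following hypotheses are in force throughout.
\begin{itemize}
\item[(H1)] We have $k_1\ge k_2\ge4$ and $k_1-k_2+3\le\ell\le k_1+k_2-3$. The transfer of $\pi$ to $\GL_4$ is cuspidal, and neither $\pi$ nor $\sigma$ has a non-trivial self-twist.
\item[(H2)] We have $p\ge5$, both representations are unramified at $p$, $\pi$ is Borel-ordinary and $\sigma$ is ordinary.
\item[(H3)] The group $G_{\QQ(\mu_{p^\infty})}$ acts absolutely irreducibly on $T/\mathfrak mT$. It contains an element acting on $T$ as $-1$, and an element $\tau$ with $T/(\tau-1)T\cong\cO$.
\end{itemize}
Hypothesis (H3) is the usual big image condition. It holds, for instance, if $p\ge7$, the product $\chi_\pi\chi_\sigma$ of the nebentype characters is non-trivial, and the image of $G_{\QQ(\mu_{p^\infty})}$ lies between $\mathrm{Sp}_4(\Zp)\times\mathrm{SL}_2(\Zp)$ and $\GSp_4(\Zp)\times\GL_2(\Zp)$.

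We keep $\pi$ fixed, and vary both the cyclotomic twist and the form $\sigma$ in its Hida family. Let $\Lambda=\cO[[\Zp^\times]]$; a \emph{component} means one of its $p-1$ local factors. We use three objects:
\begin{itemize}
\item the two-variable family $(\bz_m)$ of Hsu--Jin--Sakamoto classes (Definition \ref{def:z});
\item the Coleman map $\Col$ for the rank one quotient $\cF^{(E)}/\cF^{(D)}$ of the local conditions attached to $(E)$ and $(D)$;
\item the restriction $\bL$ of Z.~Liu's $p$-adic $L$-function for region $(D)$ \cite{Liu2}, and its specialisation $L_p(\pi\times\sigma)\in\Lambda[1/p]$. These omit the Euler factors at a finite set of primes $S$ (Proposition \ref{prop:liu}).
\end{itemize}

\begin{mainthm}\label{thm:A}
On each component,
\[ \Col(\bz_1)=C\cdot\bL, \]
where $C$ is a non-zero meromorphic function on the Hida family, independent of the cyclotomic variable. On each component where $L_p(\pi\times\sigma)\ne0$, the leading term of $(\bz_m)$ at $\sigma$ is an Euler system $(c_m)$ for $T$, with local condition $\cF^{(E)}$, such that $\Col(c_1)$ is a non-zero constant multiple of $L_p(\pi\times\sigma)$.
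\end{mainthm}

Write $\widetilde H^i_\Iw(\cF)$ for the cohomology of the Selmer complex of $T$ over $\QQ(\mu_{p^\infty})$, with Greenberg condition $\cF$ at $p$ and unramified conditions elsewhere.

\begin{mainthm}\label{thm:B}
\begin{enumerate}
\item On each component where $L_p(\pi\times\sigma)\neq0$, the module $\widetilde H^2_\Iw(\cF^{(D)})$ is torsion, and its characteristic ideal divides $L_p(\pi\times\sigma)$ in $\Lambda[1/p]$. This covers every component if $k_1-k_2+3<\ell<k_1+k_2-3$.
\item Let $j$ be as in \eqref{eq:D} and let $\chi$ be a Dirichlet character of $p$-power conductor. If $\chi=1$, suppose that neither $p^j$ nor $p^{j-1}$ is a Frobenius eigenvalue on $\mathbf D_{\mathrm{cris}}(V)$. Then
\[ L(V\otimes\chi,j)\ne0\quad\Longrightarrow\quad H^1_f(\QQ,V(j)\otimes\chi)=0. \]
\end{enumerate}
\end{mainthm}

In (2), the eigenvalue condition is automatic unless $s\in\{0,1\}$, and the $L$-value is automatically non-zero unless $s=\frac12$. The proof has four steps.
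\begin{enumerate}
\item Specialise to $\ell=j=k_1$, with arbitrary finite order characters. The kernel defining $\bz_m$ is then a rational function with a simple pole, and the dual exponential is a cup product with coefficients in the completed structure sheaf.
\item Refine the pullback from the Siegel threefold to the product of modular curves, so that it retains the geometric Sen operator in the normal direction.
\item Write the pole as the derivative of a logarithm in that direction. The failure of the logarithm to be Galois invariant gives a cup product in coherent cohomology (Theorem \ref{thm:cup}). This is the main new step.
\item Evaluate the resulting zeta integrals, and deform along the Hida family.
\end{enumerate}

\begin{remark}
The conjecture in \cite{LR2} is an exact equality along one edge of the region, for specified Eichler--Shimura bases. Theorem \ref{thm:A} includes the cyclotomic variable, but we do not compare the factor $C$ with that normalisation; its value plays no role in Theorem \ref{thm:B}. We also leave out $k_2=3$, where region $(D)$ is the single point $\ell=j=k_1$.
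\end{remark}

\subsection*{Connection with other works}

The closest result is \cite{LZ21}, which proves the Bloch--Kato conjecture at one edge of region $(F)$. Four-variable $p$-adic $L$-functions have since been constructed by Graham and Rockwood \cite{GR} and by Liu \cite{Liu1,Liu2}. We use Liu's results, and the archimedean computation of \cite{LR1}.

Computing a dual exponential at critical points goes back to Kato \cite{Kat04}, whose proof was reworked by Colmez and Wang \cite{Wang}. Burungale and Sangiovanni Vincentelli \cite{BS} have recently proved a law of this kind on modular curves using the $p$-adic Eichler--Shimura map. Our second step rests on the geometric Sen theory of Pan \cite{Pan} and Rodr\'iguez Camargo \cite{RC}. The construction of the family of classes follows ideas of \cite{GS,LRZ}, and the leading term argument of \S\ref{sec:selmer} is due to Loeffler and Zerbes \cite{LZ20}.

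\section{Setup: groups, kernels and filtrations}

\subsection{Groups}

Let $G=\GSp_4$, with multiplier $\nu$. It acts on the module $M=\Zp^4$ of row vectors by $g\cdot v=vg^{-1}$, scaling by $\kappa=\nu^{-1}$ the alternating form with $\ip{e_1}{e_4}=\ip{e_2}{e_3}=1$. The subgroup $H=\GL_2\times_{\GL_1}\GL_2$ preserves $M_1=\Zp e_1+\Zp e_4$ and $M_2=\Zp e_2+\Zp e_3$.

We have Shimura varieties $\iota:Y_H\to Y_G$ over $\QQ$, and projections from $Y_H$ to modular curves $Y_1$, $Y_2$. Representations of the level group at $p$ give sheaves. With the conventions of \cite{LSZ}, $M$ gives the Tate module of the universal abelian surface and $\kappa$ gives $\Zp(1)$. From now on $\pi$ denotes the globally generic member of its packet, and
\[ r_i=k_i-3,\qquad r=r_1-r_2\ge 0,\qquad n=r_2\ge1. \]

\subsection{Semi-invariants}

Let $\mathcal Y$ be the cone of pairs $(v,w)$ with $w=v\wedge v'\ne0$ and $\ip v{v'}=0$. The polynomial functions on $\mathcal Y$ of degree $r$ in $v$ and $n$ in $w$ form an irreducible representation $W$. The $\pi$-part of $H^*_c(Y_{G,\overline\QQ},W)$ is concentrated in degree $3$, where $\pi_{\mathrm f}\otimes V_\pi$ occurs. We have $W^*\cong W(r_1+r_2)$.

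For $u_i\in M_i$ put
\[ F_1=\ip v{u_1},\quad F_2=\ip v{u_2},\quad F_3=\text{the coefficient of $e_1\wedge e_4$ in $w$},\quad F_4=\ip w{u_1\wedge u_2}. \]
The group $H$ scales these by $\kappa,\kappa,\kappa,\kappa^2$. At the point
\begin{equation}\label{eq:coords}
v=e_1+xe_2+ye_3,\quad w=v\wedge(e_2+ye_4),\quad u_1=e_4,\quad u_2=e_2+ze_3
\end{equation}
they take the values $1,\ xz-y,\ y,\ z$.

\subsection{Hecke parameters and filtrations}\label{sec:filt}

Let $\alpha_1,\dots,\alpha_4$ and $\fa,\fb$ be the characters of $\Qp^\times$ forming the parameters of $\pi_p$ and $\sigma_p$, ordered by increasing slope. Ordinarity gives $G_{\Qp}$-stable flags in $V_\pi$ and $V_\sigma$. Their graded pieces correspond to these characters, with Hodge numbers $0,k_2-2,k_1-1,k_1+k_2-3$ and $0,\ell-1$. So $V$ has subrepresentations $V_E^+\subset V_D^+$ with constituents
\[ \Sigma_E=\{\alpha_1\fa,\alpha_1\fb,\alpha_2\fa\},\qquad \Sigma_D=\Sigma_E\cup\{\alpha_3\fa\}. \]
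Let $\cF^{(E)}\supset\cF^{(D)}$ be their annihilators in $V^*(1)$, of ranks $5$ and $4$, and let $\Gr=\cF^{(E)}/\cF^{(D)}$. We use the same notation for lattices, twists and families.

By (H1), no Hodge number of $V$ is half its weight. The unramified part of each constituent therefore sends Frobenius to a Weil number of non-zero weight. In particular, no subquotient of $V$ or $V^*$ has invariants over a field $\Qp(\mu_{mp^\infty})$.

\section{Euler system classes in families}

\subsection{$p$-adic families}

We write $p$-adic characters additively. Let $\II$ be the normalisation of the Hida family through $\sigma$, with weight character $\bt$ specialising to $\ell-2$ at $\sigma$. Let $\bj$ be the tautological character of $\Lambda$, and put $R=\II\hot\Lambda$. An arithmetic point of $R$ is a pair $(Q,j+\chi)$, where $Q$ gives a newform $\sigma_Q$ and $\chi$ has finite order.

By (H3), the $V_{\sigma_Q}$ are interpolated by a free $\II$-module $\bT_\sigma$, with an unramified subrepresentation at $p$. Put $\bT=T_\pi^*\otimes\bT_\sigma^*\hot\Lambda(1-\bj)$, for a lattice $T_\pi\subset V_\pi$. The ring $\II[1/p]$ is Dedekind, so the filtrations extend to $\bT[1/p]$ with projective graded pieces.

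The $H^1$ of each graded piece over $\Qp(\mu_m)$ embeds in a free $R[1/p]$-module by the Coleman map \cite[\S8.2]{KLZ}; injectivity follows from \S\ref{sec:filt}. For $\Gr$ we call this map $\Col$, trivialising its target by a basis at $\sigma$. Its specialisation at $\sigma$ is an isomorphism $H^1_\Iw(\Qp(\mu_{p^\infty}),\Gr)\cong\Lambda[1/p]$.

\subsection{The classes}\label{sec:classes}

Take the point \eqref{eq:coords} with $(x,y,z)=(0,1,1)$. Let $\mathcal X_G\subset\mathcal Y(\Zp)$ and $\mathcal X_2\subset M_2$ consist of the points congruent to it modulo $p$ up to unit scalars, and let $\mathcal X_1=e_4+pM_1$. All the $F_i$ are units on $\mathcal X=\mathcal X_G\times\mathcal X_1\times\mathcal X_2$.

Let $\DD_1$ be the module of measures on $\mathcal X_1$. Let $\DD_G$ and $\DD_2$ be dual to the continuous functions on $\mathcal X_G$ and $\mathcal X_2$ which are homogeneous of degrees $(r,n)$ and $\bt$. We use three \'etale classes over $\QQ$:
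\[ \boldsymbol\xi\in H^3_c(Y_G,T_\pi^*\otimes\DD_G(-r_1-r_2)),\quad \boldsymbol\mu\in H^1(Y_1,\DD_1(1)),\quad \boldsymbol\eta\in H^1(Y_2,\bT_\sigma^*\otimes\DD_2(-\bt)). \]

The map $\DD_G\to W^*$ is an isomorphism on ordinary geometric cohomology after inverting $p$, by Hida's contraction argument (cf.~\cite{TU}). As the $\pi$-part lies in a single degree, the Hochschild--Serre spectral sequence attaches a unique ordinary eigenclass $\boldsymbol\xi$ to each vector of $\pi_{\mathrm f}^{p}$. We scale the vector so that $\boldsymbol\xi$ is integral. In the same way, $\boldsymbol\eta$ comes from a non-zero map of $\bT_\sigma$ to the ordinary cohomology of $Y_{2,\overline\QQ}$ at the primitive tame level.

The class $\boldsymbol\mu$ is the Eisenstein--Iwasawa class, formed from the Siegel units attached to a tame Schwartz function $\Phi^p$ and a smoothing integer $c$. For $\phi$ locally constant and $t\ge0$, the moment $\int\phi(u)u^{\otimes t}d\boldsymbol\mu$ is the \'etale realisation of the smoothed motivic Eisenstein class attached to $\Phi^p\phi$ \cite[\S\S7, 9]{LSZ}.

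Set
\[ (\bd_1,\bd_2,\bd_3,\bd_4)=(r_1+2-\bj,\ \bj-r_2-2,\ \bj-\bt-2,\ \bt+r_2+2-\bj). \]
The kernel $\prod F_i^{\bd_i}$ has degrees $r,n,\bt$ in $v,w,u_2$. It gives a pairing $\DD_G\times\DD_1\times\DD_2\to R(r_1+\bd_4)$ of sheaves on $Y_H$, taken with full level $p$.

\begin{definition}\label{def:z}
Let $\bz_1\in H^1(\QQ,\bT)$ be the trace of $\iota^*\boldsymbol\xi\cup\boldsymbol\mu\cup\boldsymbol\eta\in H^5_c(Y_H,\bT(2))$. At the primes of $S$ we replace $\boldsymbol\xi\otimes\boldsymbol\eta$ by a fixed linear combination of translates; this and $\Phi^p$ are chosen in \S\ref{sec:tame}. For squarefree $m$ prime to $Spc$, define $\bz_m\in H^1(\QQ(\mu_m),\bT)$ in the same way, using the integral test data of \cite{HJS} at the primes dividing $m$.
\end{definition}

The smoothing multiplies $\bz_1$ by $c^2-c^{-\bd_1-\bd_4}\chi_\pi\chi_\sigma(c)^{\pm1}$. An element of $\mathrm{SO}_8$ has an even-dimensional fixed space, so (H3) forces $\chi_\pi\chi_\sigma\not\equiv1\bmod\mathfrak m$. We may therefore choose $c\equiv1\bmod p$ making this factor a unit of $R$. We divide all the $\bz_m$ by it.

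\begin{proposition}\label{prop:ES}
The $\bz_m$ satisfy the Euler system norm relations, and their localisations at $p$ lie in the cohomology of $\cF^{(E)}\bT[1/p]$.
\end{proposition}

\begin{proof}
Consider the Zariski-dense set of points $(Q,r_2+2+\chi)$ with $Q$ of weight $3$ and $\chi$ sufficiently ramified. There the kernel is a locally constant function times the polynomial $F_1^{r}F_3^{n-1}F_4$. So $\bz_m$ specialises to the realisation of a motivic class, a value of the symbol map of \cite{HJS}.

The norm relation at a prime $q$ is proved in \cite{HJS} from the $H(\QQ_q)$-equivariance of that map, so it holds for any test data at the other primes (see also \cite[Theorem 4.1.4]{Gro}). By (H3) the residual $H^0$ vanishes, so $H^1(\QQ(\mu_m),\bT)$ embeds in a free $R$-module. The relation thus holds in the family.

At the same points the classes lie in $H^1_g$ at $p$ \cite[Theorem B]{NN}. The constituents in $\Sigma_E$ have Hodge numbers $0,2,r_2+1$, all less than $j=r_2+2$, and their twists by $\chi$ are not crystalline. Hence $H^1_g$ of the quotient by $\cF^{(E)}$ is zero, as is $H^0$ of each of its three graded pieces. Applying the Coleman maps of these pieces in turn, and using density, gives the second claim.
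\end{proof}

\section{Pro-\'etale cohomology and pullback to $H$}

\subsection{Locally analytic cochains}

Let $F/\Qp$ be finite. Write $X_G,X_H,X_1,X_2$ for compatible smooth toroidal compactifications, as adic spaces over $F$, with boundary $D$. The level at $p$ is a principal congruence subgroup $K$. We may shrink it freely, since pullback is injective on all the groups below.

Cohomology of $\hO$-modules is taken on the pro-Kummer-\'etale site. We write $\varrho$ for the projection to the analytic site and $\hI\subset\hO$ for the ideal of the boundary. The class $\log\kappa\in H^1$ is the logarithm of the cyclotomic character.

Let $\cL\subset M\otimes\hO$ be the Hodge--Tate Lagrangian, and let $\fn=\Sym^2\cL(-1)\subset\operatorname{Lie}G\otimes\hO$, where $xx'$ acts as $v\mapsto\ip vxx'+\ip v{x'}x$. On $X_H$ we have $\cL=\cL_1\oplus\cL_2$ with $\cL_i=\omega_i^{-1}\otimes\hO(1)$. If $x_i$ is a local basis of $\cL_i$, then $\fn$ has the basis
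\[ N_1=x_1^2,\qquad N=x_1x_2,\qquad N_2=x_2^2. \]
The analogue of $\fn$ for $H$ is spanned by $N_1,N_2$. We write $\cN$ for the line spanned by $N$.

For each of our Shimura varieties, we use two results of Rodr\'iguez Camargo \cite[\S6.2 and Theorem 1.1.9]{RC}. Here $U_\infty$ is the preimage of $U$ in the $K$-tower.
\begin{itemize}
\item For a basis of affinoids $U$, the derived locally analytic vectors of $R\Gamma(U_\infty,\hO)$ and $R\Gamma(U_\infty,\hI)$ are concentrated in degree $0$.
\item The sheaf $\fn$, acting by derivations, kills the locally analytic sections of $\hO$.
\end{itemize}
They are stated over $\Cp$, and descend to $F$ because $F$ is a topological direct summand of $\Cp$.

Let $B$ be a Banach space on which $K$ acts locally analytically for the operator norm. By the first result and the comparison theorems of \cite{RR}, $R\varrho_*(B\hot\hI)$ is computed by the normalised homogeneous locally analytic cochains of $K$ with values in $B\hot\hI(U_\infty)^{\mathrm{la}}$. The same holds for $\hO$.

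By the second result, differentiating a cochain and restricting it to $\fn$ is a map of complexes to the Koszul complex of $\fn$. We call this map $\res_\fn$. It is compatible with cup products and connecting maps.

\subsection{Finite rank coefficients}

Let $\mathcal E$ be the $\hO$-module attached to an algebraic representation of the stabiliser of $\cL$. Then $H^q(\fn,\mathcal E)=\bigoplus_i\cV^q_i\otimes\hO(i)$ for automorphic vector bundles $\cV^q_i$.

\begin{lemma}\label{lem:finite}
There are exact sequences
\[ 0\to\cV_0^{q-1}\xrightarrow{\ \log\kappa\ }R^q\varrho_*\mathcal E\xrightarrow{\ \res_\fn\ }\cV_0^q\to0. \]
The same holds for $\mathcal E\otimes\hI$, with the outer terms twisted by $-D$.
\end{lemma}

\begin{proof}
Over $\Cp$, cup product identifies $R^q\varrho_*\hO$ with $\Omega^q(\log D)(-q)$, and $R^q\varrho_*\hI$ is its twist by $-D$ \cite{DLLZ,LLZ}. The class of the Hodge--Tate sequence is the Kodaira--Spencer isomorphism, up to normalisation (cf.~\cite[Theorem 1.1.4]{RC}), and $\res_\fn$ sends this class to the identity of $\fn$. So $\res_\fn:R^q\varrho_*\mathcal E\to\bigoplus_i\cV_i^q\hot\Cp(i)$ is an isomorphism for $\mathcal E=\hO$. It is then an isomorphism for every $\mathcal E$, by the projection formula and the five lemma. Now apply Tate's computation of $H^*(F,\Cp(i))$.
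\end{proof}

We need the following three cases, in which Kostant's theorem gives a single non-zero $\cV^q_0$.
\begin{enumerate}
\item[(a)] On $X_G$, take $\mathcal E=W^*\otimes\hO(2-n)$. Then $q=2$, and $\cV:=\cV_0^2$ is the bundle of Siegel forms of weight $(r_1+3,1-r_2)$. It has no global sections, so
\[ H^3(X_G,W^*\otimes\hI(2-n))=H^1(X_G,\cV(-D)). \]
\item[(b)] On $X_1$ or $X_H$, take $\mathcal E=\cK:=\TSym^nM_1\otimes\cL_1$. The Tate twists which occur are $n+1,0$ on $X_1$, and $n+1,n,0,-1$ on $X_H$. As $n\ge1$, we get $q=1$ and $\cV_0^1=\omega_1^{n+1}$. On any open $U\subset X_1$, the quotient map $\cK\to\omega_1^{n-1}\otimes\hO(1)$ is an isomorphism on $H^1$, both groups being $H^0(U,\omega_1^{n+1})$.
\item[(c)] On $X_2$, take $\mathcal E=\TSym^kM_2\otimes\hO(-k)$ with $k>0$. The inclusion of $\cL_2^k(-k)$ identifies $H^1(X_2,\mathcal E)$ with $H^1(X_2,\omega_2^{-k})$.
\end{enumerate}

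\subsection{A refined pullback}

\begin{proposition}\label{prop:pull}
For $B$ as above, pullback to $X_H$ lifts, functorially in $B$, to a morphism
\[ \tilde\iota^*:\iota^{-1}R\varrho_*(B\hot\hI)\longrightarrow R\varrho_*\big[B\hot\hI\xrightarrow{\ N\ }B\hot\hI\otimes\cN^*\big], \]
with the complex placed in degrees $0,1$. Under $\res_\fn$, its second component becomes contraction with $N$.
\end{proposition}

\begin{proof}
For a locally analytic $q$-cochain $\varphi$, an element $Z\in\operatorname{Lie}G$ and $h_i\in K\cap H$, put
\[ (i_Z\varphi)(h_0,\dots,h_{q-1})=\sum_{i=0}^{q-1}(-1)^i\frac{d}{dt}\Big|_{t=0}\varphi(h_0,\dots,h_i,e^{tZ}h_i,\dots,e^{tZ}h_{q-1}). \]
This is the derivative of the usual homotopy between the identity and left translation by $e^{tZ}$. Hence $d\,i_Z+i_Zd$ is the action of $Z$ on the values of $\varphi$.

Write the inclusion of $\cN$ as $\sum_aZ_a\otimes f_a$, with $Z_a\in\operatorname{Lie}G$ and $f_a$ sections of $\cN^*$ on the tower over $X_H$. Put $i_N\varphi=\sum_af_a\cdot\iota^*(i_{Z_a}\varphi)$. The inclusion is $K\cap H$-equivariant, so $i_N\varphi$ is a homogeneous cochain. Since $N$ kills locally analytic functions, $d\,i_N+i_Nd=N\circ\iota^*$, with $N$ acting on $B$ alone. So $\varphi\mapsto(\iota^*\varphi,i_N\varphi)$ is the required map. The last assertion follows by differentiating the formula for $i_Z$.
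\end{proof}

\section{A cup product formula}

\subsection{Statement}

Fix $v^0=v^0_1+v^0_2\in M$ and $u^0\in M_1$ with $\ip{v^0}{u^0}=1$ and $v_2^0$ primitive. Let $\mathfrak B$ be the closed ball of radius $|p|^3$ about $v^0$ in the rigid projective space of $M$. Let $A\supset W$ be the Banach space of analytic functions of degrees $(r,n)$ on the part of $\mathcal Y$ above $\mathfrak B$. Let $\DD$ be the module of measures on $u^0+p^3M_1$. Consider arbitrary classes
\[ \xi\in H^3(X_G,A^*\hot\hI(2-n)),\qquad \mu\in H^1(Y_{1,F},\DD(1)),\qquad \eta\in H^1(X_2,\omega_2^{-r_1-1}). \]
We view $\eta$ as in case (c). The kernel $F_2^{r+1}F_4^n/F_1$ then defines a cup product
\[ \{\xi,\mu,\eta\}\in H^5(X_H,\hI(2))=H^2(X_H,\Omega^2)\cup\log\kappa. \]

The classes also have classical images. By (a), restricting $\xi$ to $W$ gives $\xi_{\mathrm{coh}}\in H^1(X_G,\cV(-D))$. By (b), the moment $\int u^{\otimes(n-1)}d\mu$ gives a modular form $E_\mu$ of weight $n+1$, which we also regard as an element of $H^1(X_1,\cK)$. Finally, $\iota^*\cV$ has a unique summand $\omega_1^{1-n}\otimes\omega_2^{r_1+3}$. Projecting to it defines the coherent cup product $\ip{\xi_{\mathrm{coh}}}{E_\mu\boxtimes\eta}\in H^2(X_H,\Omega^2)$ of \cite[\S3.4]{LR1}.

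\begin{theorem}\label{thm:cup}
There is a non-zero constant $c_0$, depending only on $r_1$ and $r_2$, such that
\[ \{\xi,\mu,\eta\}=c_0\,\ip{\xi_{\mathrm{coh}}}{E_\mu\boxtimes\eta}\cup\log\kappa. \]
\end{theorem}

\subsection{The Cauchy transform}

We use the coordinate $z(v)=\ip{v_1^0}v/\ip v{u^0}$, which depends only on the $M_1$-component of $v$. Let $P$ be the Banach space of functions $f(v)=f_0(z)/\ip v{u^0}$ with $f_0$ analytic on $|z|\le|p|$. Put
\[ \hat\mu=\int\frac{u^{\otimes n}}{\ip{\,\cdot\,}u}\,d\mu(u)\in H^1(X_1,\TSym^nM_1\otimes P\hot\hO). \]
Let $\mathcal M=\cL_2^{-r_1-1}(r+1+2n)=\omega_2^{r_1+1}\otimes\hO(n)$. On $X_H$ define
\[ \beta:\TSym^nM_1\otimes P\hot\hO\to A\hot\mathcal M,\qquad u^{\otimes n}\otimes f\mapsto\ip v{x_2}^{r+1}\ip w{u\wedge x_2}^nf(v)\otimes x_2^{-r_1-1}. \]
Then $\{\xi,\mu,\eta\}=\Theta\cup\eta$, where $\Theta=\iota^*\xi\cup\beta(\hat\mu)$ lies in
\begin{equation}\label{eq:H4}
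H^4(X_H,\omega_2^{r_1+1}\otimes\hI(2))=H^1(X_H,\Omega^2\otimes\omega_2^{r_1+1})\cup\log\kappa.
\end{equation}
The equality follows from Lemma \ref{lem:finite}, since the corresponding coherent $H^2$ vanishes by Serre duality.

Choose an affinoid $U\subset Y_2$ which meets every geometric component, and on which $\ip{v^0}{x_2}$ has absolute value $1$ for a unimodular basis $x_2$ of $\cL_2$. This is possible because the Hodge--Tate image of each component contains $\mathbf P^1(\Qp)$. Let $X_U\subset X_H$ be its preimage, a union of components of $X_1\times U$.

On each component, the coherent group in \eqref{eq:H4} is $H^1(X_1,\Omega^1)\otimes H^0(X_2,\Omega^1\otimes\omega_2^{r_1+1})$, by the K\"unneth formula. Hence \emph{restriction to $X_U$ is injective on \eqref{eq:H4}}.

\subsection{Taking a primitive}

On $X_U$ normalise $x_2$ by $\ip{v^0}{x_2}=1$. Let $\mathcal G$ be the sheaf of functions on $\mathfrak B$ of the form
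\[ g(v)=g_0(z)+b\log\frac{\ip v{u^0}}{\ip v{x_2}}, \]
where $b\in\hO$ and $g_0$ is analytic on $|z|\le|p|^3$ with coefficients in $\hO$. Both $\mathcal G$ and the map $b:\mathcal G\to\hO$ are $K\cap H$-equivariant. Let $\partial(g\otimes x_1)$ be the derivative of $g$ in the direction $x_1$.

The operator $N$ kills $\ip v{x_2}$. It also kills $\ip w{u\wedge x_2}$ for $u\in M_1$, since $Nu$ is a multiple of $x_2$. On $\mathcal G$ it acts, up to sign, as $g\mapsto\ip v{x_2}\partial(g\otimes x_1)$. Therefore the map
\[ \beta':\TSym^nM_1\otimes\mathcal G\otimes\cL_1\to A\hot\mathcal M\otimes\cN,\qquad u^{\otimes n}\otimes g\otimes x_1\mapsto\pm\ip v{x_2}^r\ip w{u\wedge x_2}^ng\otimes x_2^{-r_1-1}\otimes N \]
satisfies
\begin{equation}\label{eq:homotopy}
N\circ\beta'=\beta\circ\partial.
\end{equation}
Let $\mathcal A^\bullet=[A\hot\mathcal M\otimes\cN\xrightarrow{N}A\hot\mathcal M]$, in degrees $-1,0$. On constant functions $g$, the map $\beta'$ is defined over all of $X_H$, takes values in $W$, and is killed by $N$. So it gives a map of complexes $\beta_0:\cK[1]\to\mathcal A^\bullet$.

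\begin{proposition}\label{prop:log}
In $H^1(X_U,\mathcal A^\bullet)$ we have $\beta(\hat\mu)=\pm\beta_0(E_\mu\cup\log\kappa)$.
\end{proposition}

\begin{proof}
\emph{Step 1: local primitives.} Cover $X_1$ by the open sets
\[ X'=\{|z(x_1)|\ge|p|^2\},\qquad X''=\{|z(x_1)|\le|p|\}. \]
On $X''$ there is an evaluation map $\ev:P\hot\hO\to\cL_1$, given by $f\mapsto f(x_1)x_1$. Write $x'=\ip{v_1^0}{x_1}$ and $x''=\ip{x_1}{u^0}$. The equation $\partial(g\otimes x_1)=f$ reads
\[ (x'-x''z)\,g_0'(z)+bx''=f_0(z). \]
Over $X'$, take $x'=1$. Then $1-x''z$ is invertible on $|z|<|p|^2$, so there is a solution on $|z|\le|p|^3$ for every $b$. Over $X''$, take $x''=1$ and $b=f_0(x')$. Then $(f_0(z)-b)/(x'-z)$ is analytic on $|z|\le|p|$, so again there is a solution. In both cases $g$ is determined by $f$ and $b$ up to a constant.

Let $\mathcal Q\subset(P\hot\hO)\oplus\cL_1$ be the subsheaf generated by all sections over $X'$ and by the graph of $\ev$ over $X''$. On $X_U$, let $\mathcal P$ be the sheaf of pairs consisting of $(f,e)\in\mathcal Q$ and $\tilde g\in\mathcal G\otimes\cL_1$ with $\partial\tilde g=f$ and $b(\tilde g)=e$. We have shown that
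\begin{equation}\label{eq:ext}
0\to\cL_1\to\mathcal P\to\mathcal Q\to0
\end{equation}
is exact.

\emph{Step 2: lifting $\hat\mu$.} On $X''$ we have $\ev(\hat\mu)=E_\mu$. Indeed, by (b) this can be checked in the quotient $\omega_1^{n-1}\otimes\hO(1)$ of $\cK$. There $u^{\otimes n}\otimes x_1/\ip{x_1}u$ becomes the image of $u^{\otimes(n-1)}$.

The quotient $\mathcal Z$ of $(P\hot\hO)\oplus\cL_1$ by $\mathcal Q$ vanishes on $X'$. By Mayer--Vietoris, cohomology with values in $\TSym^nM_1\otimes\mathcal Z$ can be computed on $X''$. The image there of $(\hat\mu,E_\mu)$ is that of $E_\mu-\ev(\hat\mu)=0$. So this pair lifts to a class $\tilde\mu\in H^1(X_1,\TSym^nM_1\otimes\mathcal Q)$.

Pull $\tilde\mu$ back to $X_U$, and let $\delta\tilde\mu\in H^2(X_U,\cK)$ be its boundary under \eqref{eq:ext}. By \eqref{eq:homotopy}, $\beta'$ is a null-homotopy of the map $\TSym^nM_1\otimes\mathcal P\to\mathcal A^\bullet$ induced by $\beta$. Hence $\beta(\hat\mu)=\pm\beta_0(\delta\tilde\mu)$.

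\emph{Step 3: reduction to a small open set.} Since $n+1\ge2$, we have $H^1(X_U,\omega_1^{n+1})=0$. By (b),
\[ H^2(X_U,\cK)=H^0(X_U,\omega_1^{n+1})\cup\log\kappa. \]
By analytic continuation, it suffices to prove $\delta\tilde\mu=\pm E_\mu\cup\log\kappa$ on some non-empty open subset of each component. We take one on which $|z(x_1)|\le|p|^3$. There $\mathcal Q=P\hot\hO$ and $\tilde\mu=\hat\mu$.

\emph{Step 4: the boundary.} We have $\cL_1\otimes\cL_2=(\omega_1\otimes\omega_2)^{-1}\otimes\hO(2)$. Choose $x_1\otimes x_2$ to be the product of a finite level basis of $(\omega_1\otimes\omega_2)^{-1}$ and the standard basis of $\Zp(2)$ on the tower. The function
\[ \mathcal R(v,u)=\frac{\ip vu}{\ip v{x_2}\ip{x_1}u} \]
then transforms under $K\cap H$ by $\kappa^{-1}$. Finite level functions are dense in $\hO$. So after shrinking the open set and the level, we can choose the basis so that $\mathcal R\equiv1\bmod p$. The section
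\[ \tilde g_u=\log\mathcal R(\cdot,u)\otimes\frac{x_1}{\ip{x_1}u} \]
of $\mathcal G\otimes\cL_1$ satisfies $\partial\tilde g_u=1/\ip{\cdot}u$ and $b(\tilde g_u)=\ev(1/\ip\cdot u)$. Thus integrating $u^{\otimes n}\otimes\tilde g_u$ lifts the Cauchy transform to $\TSym^nM_1\otimes\mathcal P$.

An element $h\in K\cap H$ changes this lift by $-\log\kappa(h)$ times the composite of the Cauchy transform with $\ev$. Hence $\delta\hat\mu=\pm\ev(\hat\mu)\cup\log\kappa=\pm E_\mu\cup\log\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cup}}

The complex in Proposition \ref{prop:pull}, for $B=A^*(2-n)$, pairs with $\mathcal A^\bullet$. We have $\Theta=\tilde\iota^*\xi\cup\beta(\hat\mu)$ for this pairing. Proposition \ref{prop:log} and the injectivity of restriction give, on all of $X_H$,
\[ \Theta=\pm\,\tilde\iota^*\xi\cup\beta_0(E_\mu)\cup\log\kappa. \]
As $\beta_0$ takes values in $W$, we may replace $\xi$ by its image in the cohomology of $W^*$.

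It remains to identify the morphism
\[ \tilde\iota^*(-)\cup\beta_0(E_\mu):\ \iota^{-1}R\varrho_*(W^*\otimes\hI(2-n))\longrightarrow R\varrho_*(\omega_2^{r_1+1}\otimes\hI(2)). \]
Both complexes begin in degree $2$, and $\xi_{\mathrm{coh}}$ lies in $H^1(R^2\varrho_*)$. So we only need the map on $R^2\varrho_*$, which we compute by applying $\res_\fn$.

Complete $x_1$ to a basis $x_1,y_1$ of $M_1\otimes\hO$. The class $E_\mu$ is represented by the cocycle $N_1\mapsto E_\mu\,y_1^{\otimes n}\otimes x_1$, $N_2\mapsto0$, up to a fixed constant. So our map is $E_\mu$ times evaluation on the chain
\[ (N\wedge N_2)\otimes\ip v{x_2}^r\ip w{y_1\wedge x_2}^n\ \in\ \textstyle\bigwedge^2\fn\otimes W. \]
This is a cycle, because $N$ and $N_2$ kill the function.

Consider the Borel subalgebra stabilising the flag $(x_2,\ y_1\wedge x_2)$. The function is a highest weight vector for it, and $N,N_2$ are exactly the positive root vectors in $\fn$. So the cycle spans the highest weight space of $\bigwedge^\bullet\fn\otimes W$, and is not a boundary. Evaluation on it is therefore a non-zero multiple of the projection $\iota^*\cV\to\omega_1^{1-n}\otimes\omega_2^{r_1+3}$. Taking the cup product with $\eta$ finishes the proof. \qed

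\section{Local zeta integrals}

\subsection{Tame test data}\label{sec:tame}

Let $q$ be a prime. Let $\widetilde G=G\times_{\GL_1}\GL_2$, containing $H$ by $h\mapsto(\iota(h),h_2)$, and let $\widetilde N\supset N_H$ be the upper unipotent subgroups. We give $\widetilde N/N_H$ the coordinates $(x,y,z)$ for which the top rows are those in \eqref{eq:coords}. Let $\psi$ be an unramified additive character, and take Whittaker models with respect to $\psi(x+z)$. For a Whittaker function $\mathsf W$ of $\pi_q\otimes\sigma_q$, Novodvorsky's integral is
\[ Z(\mathsf W,\Phi,s)=\int_{N_H\backslash H}\mathsf W(h)\Phi((0,1)h_1)|\nu(h)|^s\,dh=\int_{\QQ_q^2}\Phi(u)\,Z^0(h_u\mathsf W)\,du. \]
Here $h_u\in\mathrm{SL}_2\times1$ has bottom row $u$, and
\[ Z^0(\mathsf W)=\int_{N_{\GL_2}\backslash\GL_2}\mathsf W(\operatorname{diag}(\det g,g,1),g)\,|\det g|^{s-1}dg. \]

Let $N_a$ be the conjugate of $\widetilde N(\ZZ_q)$ whose simple root coordinates lie in $q^{-a}\ZZ_q$. Its image in $\widetilde N/N_H$ is the box $|x|,|z|\le q^a$, $|y|\le q^{2a}$. Put
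\[ \mathrm{Av}_a\mathsf W=\operatorname{vol}(N_a\cap N_H)^{-1}\int_{N_a}\psi^{-1}(n')\,n'\mathsf W\,dn'. \]

\begin{lemma}\label{lem:av}
For $a$ large in terms of the level of $\mathsf W$, we have $Z^0(\mathrm{Av}_a\mathsf W)=c_q\mathsf W(1)$, where $c_q>0$ depends only on the Haar measures.
\end{lemma}

\begin{proof}
Let $(c',d')$ be the bottom row of $g$. Averaging over the Klingen unipotent radical integrates $\psi((d'-1)x-c'y)$. This forces $d'\equiv1\bmod q^a$ and $c'\equiv0\bmod q^{2a}$. Averaging over the two remaining root groups then forces $\det g\equiv1\bmod q^a$. On this set $\mathsf W$ equals $\mathsf W(1)$. Its volume is proportional to $q^{-4a}$, which cancels the volume of the box.
\end{proof}

At each $q\in S$ we take a vector of $\pi_q$ whose Whittaker function is non-zero at $1$, together with the new vector of the Hida family. We apply $\mathrm{Av}_a$ for a fixed large $a$ and clear denominators. For $\Phi_q$ we take the indicator function of a small neighbourhood of $(0,1)$. The local integral is then a non-zero constant, the same for every $\sigma_Q$, every unramified twist and every $s$. Outside $S\cup\{p\}$ the data defining $\bz_1$ are spherical.

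\subsection{The integral at $p$}

In this subsection $\fa$ and $\fb$ may be ramified. Realise $\pi_p\otimes\sigma_p$ as the principal series in which the ordinary vector is supported on the big cell. Let $\mathsf W_f$ be the Jacquet integral of a section $f$. Define
\begin{equation}\label{eq:lambda}
\lambda_1=\alpha_3\fa|\cdot|^{s-1},\quad\lambda_2=(\alpha_2\fa)^{-1}|\cdot|^{-s},\quad\lambda_3=(\alpha_1\fb)^{-1}|\cdot|^{-s},\quad\lambda_4=\alpha_2\fb|\cdot|^{s-1}.
\end{equation}
The bottom rows of $g\in\widetilde G$ give a point $(v,w,u_2)$. Put $\mathsf K(g,u_1)=\lambda_0(\nu(g))\prod_i\lambda_i(F_i)$, where $\lambda_0$ is defined by $\lambda_0\lambda_1\lambda_2\lambda_3\lambda_4^2=|\cdot|^{s-1}$.

Comparing characters of the torus shows that $f\,\mathsf K(\cdot,u_1)$ is a density on the flag variety of $\widetilde G$. It also shows that $I^0(f)=\int f\,\mathsf K(\cdot,e_4)$ transforms like $Z^0(\mathsf W_f)$ under the stabiliser of $e_4$ in $H$.

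\begin{lemma}\label{lem:p}
If $f\otimes\Phi$ has compact support in the locus where all $F_i\neq0$, then
\[ Z(\mathsf W_f,\Phi,s)=\pm c_p\prod_{\lambda\in\Sigma_E}\gamma(s,\lambda)^{-1}\cdot\int f(g)\Phi(u_1)\mathsf K(g,u_1). \]
Here $\gamma$ is Tate's local factor, and the sign depends only on the values of the characters at $-1$.
\end{lemma}

\begin{proof}
Both sides are rational in the unramified twists of the characters. We may therefore suppose that the twists are generic and that each $|\lambda_i|$ is a positive power of $|\cdot|$. Then $I^0$ converges for every $f$. By the generic uniqueness of such functionals \cite{Sou}, it is proportional to $Z^0(\mathsf W_f)$.

To find the ratio, take $f$ compactly supported in the big cell and $a$ large. Then $I^0(\mathrm{Av}_af)=\pm J\cdot\mathsf W_f(1)$, where by \eqref{eq:coords}
\[ J=\int_{|x|,|z|\le p^a,\ |y|\le p^{2a}}\lambda_2(xz-y)\lambda_3(y)\lambda_4(z)\psi(x+z)\,dx\,dy\,dz. \]
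Write $\Gamma(\lambda)=\int_{|x|\le p^a}\lambda(x)\psi(x)dx$, so that $\Gamma(\lambda^{-1}|\cdot|^{-s})=\gamma(s,\lambda)$ for large $a$. The integral over $x$ vanishes unless $|y/z|\le p^a$, and then it equals $\lambda_2(z)\psi(y/z)\Gamma(\lambda_2)$. The integral over $y$ next contributes $\lambda_3(z)|z|\Gamma(\lambda_3)$. Hence
\[ J=\Gamma(\lambda_2)\Gamma(\lambda_3)\Gamma(\lambda_2\lambda_3\lambda_4|\cdot|)=\gamma(s,\alpha_2\fa)\gamma(s,\alpha_1\fb)\gamma(s,\alpha_1\fa). \]
Compare with Lemma \ref{lem:av}, and integrate against $\Phi$.
\end{proof}

\section{The reciprocity law}

Fix an isomorphism $\overline\QQ_p\cong\mathbf C$. Let $\theta$ be a primitive Dirichlet character of squarefree conductor $m$ prime to $Spc$, and extend the coefficients to contain its values. For a point $x=(Q,j+\chi)$ in region $(D)$, put
\[ L^*(x,\theta)=\prod_{\lambda\in\Sigma_D}\gamma(s,\lambda\chi_p\theta_p)^{-1}\cdot L^{S\cup\{p\}}(\pi\times\sigma_Q\times\chi\theta,s), \]
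where $\Sigma_D$ is formed for $\sigma_Q$. The product is the modified Euler factor of Coates and Perrin-Riou.

\subsection{The $p$-adic $L$-function}

\begin{proposition}[Liu]\label{prop:liu}
For $S$ sufficiently large there are elements $\bL^\theta\in R\otimes_\II\operatorname{Frac}\II$, regular at arithmetic points of $\II$, such that
\[ \bL^\theta(x)=\Omega(Q)\,E_\infty(x)\,L^*(x,\theta) \]
for every $x=(Q,j+\chi)$ in region $(D)$. The archimedean factor $E_\infty$ is non-zero, and up to sign it depends only on $j$ and the weights. The number $\Omega(Q)$ is independent of $j,\chi,\theta$. We can arrange that $\Omega(\sigma)\ne0$ and that $\bL=\bL^1$ is non-zero on every component.
\end{proposition}

\begin{proof}
The formula is \cite[Theorem 1.0.1]{Liu2}, restricted to $\pi$ and with the cyclotomic variable shifted. That theorem requires the ordinary Hecke algebras to be \'etale over weight space at the points concerned. For $\GL_2$ this is Hida's theorem.

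At $\pi$, a tangent vector to the fibre of the weight map gives a first-order symplectic deformation of $V_\pi$ which is ordinary with constant weights. This deformation is de Rham, so by purity it defines a class in the adjoint Bloch--Kato Selmer group. That group vanishes by \cite{Tho}, as $V_\pi$ is irreducible over $\QQ(\mu_{p^\infty})$. The deformation determines the spherical and $U_p$-eigenvalues, so the tangent vector is zero. Thus the Hecke algebra is unramified at $\pi$. Being finite and torsion-free over a regular ring, it is \'etale there.

Up to an explicit non-zero constant, Liu's factor $\Omega(Q)$ is the product of two Fourier coefficients, with indices that we may choose, of the forms
\[ \sum_\varphi\frac{B^\dagger(\varphi)}{\mathbf P(\varphi,\varphi)}\,\varphi\qquad\text{and}\qquad\sum_f\frac{a(f)}{\mathbf P(f,f)}\,f. \]
The sums run over orthogonal bases of the ordinary holomorphic eigenspaces of $\pi$ and $\sigma_Q$, at fixed tame levels. Here $B^\dagger$ is a modified Bessel period and $a$ is a fixed Fourier coefficient.

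Since $\pi_p$ is unramified, part (iii) of the main theorem of \cite{Liu1} gives Bessel data for which $B^\dagger\ne0$. The Hecke character in these data extends to a family as required in \cite{Liu2}: multiply it by the square root of the variation of the central character, composed with the norm. For a sufficiently deep tame level, $a$ is non-zero on an oldform of each $\sigma_Q$.

Both sums are then non-zero. In the absence of self-twists they are non-zero on the identity component of the Shimura variety, so they have non-zero Fourier coefficients. Taking a linear combination over the index for $\GL_2$, we make $\Omega$ non-zero at $\sigma$ and at one point of weight $k_1$. At the latter point $s=k_2/2-1\ge1$ is critical, and the $L$-values there are non-zero by Jacquet--Shalika and Shahidi. So $\bL\ne0$ on every component.
\end{proof}

We define $L_p(\pi\times\sigma)$ to be the specialisation of $\bL$ at $\sigma$. From now on we work on a fixed component.

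\subsection{The dual exponential}

Let $\bz_m^\theta\in H^1(\QQ,\bT\otimes\theta^{-1})$ be the image of $\bz_m$.

\begin{proposition}\label{prop:values}
For all but finitely many $Q$ of weight $k_1$ there is a constant $c(Q)\ne0$ such that, for $x=(Q,k_1+\chi)$ with $\chi$ sufficiently ramified,
\[ \Col(\bz_m^\theta)(x)=c(Q)\,Z_\theta(x)\,L^*(x,\theta). \]
Here $Z_1=1$, and $Z_\theta\in\operatorname{Frac}R$ has no pole along the fibre over $\sigma$.
\end{proposition}

\begin{proof}
We discard the finitely many $Q$ at which $\boldsymbol\eta$ or the trivialisation of $\Col$ degenerates, or at which $\sigma_{Q,p}$ is not a principal series. Choose bases $y_\pi$ of $(V_\pi\otimes\Cp(k_1-1))^{G_{\Qp}}$ and $y_Q$ of $(V_{\sigma_Q}\otimes\Cp)^{G_{\Qp}}$. Then $y=y_\pi\otimes y_Q$ lies in $V_D^+\otimes\Cp(k_1-1)$ and generates its quotient by $V_E^+$.

The representation $\Gr$ is an unramified twist of $k_1-\bj$. So the interpolation formula for the Coleman map \cite[Appendix B]{LZ14} gives
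\begin{equation}\label{eq:col}
\Col(\bz_m^\theta)(x)\sim\gamma(s,\alpha_3\fa\chi_p\theta_p)^{-1}\,\ip{\exp^*\bz^\theta_{m,x}}y.
\end{equation}
Here $\sim$ allows a non-zero factor depending only on $Q$ and one depending only on $\theta$. We compute $\exp^*$ over a field $F$ trivialising the finite order characters. By Kato's formula \cite[II.1.4.1]{Kat93},
\[ \bz^\theta_{m,x}\cup y=\ip{\exp^*\bz_{m,x}^\theta}y\log\kappa\quad\text{in }H^1(F,\Cp). \]

At $x$ the kernel $\prod F_i^{\bd_i}$ is $\phi\cdot F_2^{r+1}F_4^n/F_1$, with $\phi$ locally constant on $\mathcal X$. Write $\phi$ as a finite sum of products $\phi_G\phi_1\phi_2$, where $\phi_G$ and $\phi_1$ are indicator functions of small balls, and pass to a level fixing these. The classes
\[ \xi=y_\pi(\phi_G\boldsymbol\xi),\qquad\mu=\phi_1\boldsymbol\mu,\qquad\eta=y_Q\Big(\int\phi_2(u)u^{\otimes(r_1+1)}d\boldsymbol\eta\Big) \]
are as in Theorem \ref{thm:cup}; the conditions on $v^0,u^0$ can be met because $F_1$ and $F_2$ are units on $\mathcal X$. The twist by $\chi\theta$ multiplies $\eta$ by the locally constant function $\chi\theta\circ\nu$.

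The primitive comparison isomorphism with compact supports identifies the \'etale and coherent traces \cite{LLZ}. So Theorem \ref{thm:cup} expresses $\ip{\exp^*\bz^\theta_{m,x}}y$ as a fixed multiple of the sum of the traces of $\ip{\xi_{\mathrm{coh}}}{E_\mu\boxtimes\eta}$. These traces are normalised with respect to the original level.

We identify the three classes. The comparison isomorphism is injective and Hecke-equivariant. So $y_\pi$ and $y_Q$ give embeddings of $\pi_{\mathrm f}$ and $\sigma_{Q,\mathrm f}$ into coherent $H^1$, which do not depend on $\chi$ or $\theta$. By the compatibility of \'etale and de Rham realisations, $E_\mu$ is a fixed non-zero multiple of the smoothed Eisenstein series of weight $n+1$ attached to $\Phi^p\phi_1$ \cite[\S7.2]{LSZ}. This is the value of the usual real-analytic Eisenstein series at $s=(1-n)/2$, which corresponds to $j=\ell=k_1$.

By \cite[\S3.4 and \S\S5--6]{LR1}, the coherent pairing is Novodvorsky's global integral, multiplied by the non-zero Whittaker periods of the two embeddings, and its archimedean factor is finite and non-zero. The unramified factors give the partial $L$-function. Those at $S$ are constant, by \S\ref{sec:tame}.

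It remains to treat the primes dividing $pm$. As $\boldsymbol\xi$ is an eigenclass for the operators $U_t$, its restriction to the contracted ball $t\mathcal X_G$ is $t\boldsymbol\xi$ divided by the eigenvalue. Indicator functions satisfy the same relation in the principal series. The ordinary line is unique, so up to one scalar the vector of $\pi_p$ attached to $\phi_G$ is the section $\phi_G$ itself. The same holds for $\phi_2$.

The test vector at $p$ is therefore the section given by $\phi\cdot\lambda_0^{-1}(\nu)$ on $\widetilde G(\Zp)\times\mathcal X_1$. For $\sigma_Q\otimes\chi\theta$, the restriction of $\lambda_i$ in \eqref{eq:lambda} to $\Zp^\times$ is the inverse of the finite order part of $\bd_i$. So the integral in Lemma \ref{lem:p} is a volume, independent of $x$. The three factors from that lemma and the one in \eqref{eq:col} make up the product over $\Sigma_D$.

At $q\mid m$ the test data are fixed translates of spherical vectors. The local integral is a rational function of $\chi(q)q^{-s}$ and the Hecke eigenvalues of $\sigma_Q$, and for each $Q$ it is regular when $\operatorname{Re}s\gg0$. So it is interpolated by an element of $\operatorname{Frac}R$ with no pole along the fibre over $\sigma$. Let $Z_\theta$ be the product of these elements, the ratio of the smoothing factors for $\theta$ and $1$, and the constants depending on $\theta$.
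\end{proof}

\begin{theorem}\label{thm:erl}
There is $C\in(\operatorname{Frac}\II)^\times$ such that $\Col(\bz_m^\theta)=\pm C\,Z_\theta\,\bL^\theta$ for every $\theta$, with sign $+$ for $\theta=1$.
\end{theorem}

\begin{proof}
Expand $\Col(\bz_1)=\sum A_iY^i$ and $\bL=\sum B_iY^i$ in a coordinate $Y$ on our component. Choose $i$ with $B_i\neq0$, and put $C=A_i/B_i$.

A bounded power series with infinitely many zeros vanishes. So Propositions \ref{prop:liu} and \ref{prop:values} show, for almost all $Q$ of weight $k_1$, that $\Omega(Q)\ne0$ and
\[ \Col(\bz_m^\theta)(Q,\cdot)=\pm\frac{c(Q)}{\Omega(Q)E_\infty}\,(Z_\theta\bL^\theta)(Q,\cdot). \]
Taking $\theta=1$ identifies the scalar with $C(Q)$; in particular $C\ne0$. There are infinitely many such $Q$, so the identities hold on the whole family.
\end{proof}

This proves the first assertion of Theorem \ref{thm:A}.

\section{Bounds for Selmer groups}\label{sec:selmer}

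We use the theory of Euler systems with local conditions in the following form (\cite[\S12]{KLZ} and \cite[\S\S5.2--5.3]{MR}). Let $T'$ be a finite order twist of $T$ satisfying (H3), and let $\cF\subset T'$ be a saturated $G_{\Qp}$-stable submodule; the local invariants vanish by \S\ref{sec:filt}. Suppose there is an Euler system $(c_m)$ for $T'$ with local condition $\cF$ and $c_1\ne0$. Then $\widetilde H^2_\Iw(\cF)$ is torsion. If moreover $\widetilde H^1_\Iw(\cF)$ has rank one, then
\begin{equation}\label{eq:bound}
\operatorname{char}\widetilde H^2_\Iw(\cF)\ \big|\ \operatorname{char}\big(\widetilde H^1_\Iw(\cF)/\Lambda c_1\big)\quad\text{in }\Lambda[1/p].
\end{equation}
The module $\widetilde H^1_\Iw(\cF)$ is torsion-free, and when $\widetilde H^2_\Iw(\cF)$ is torsion its rank is $\operatorname{rank}\cF-4$, by the Euler characteristic formula. In particular, \emph{every Euler system with local condition $\cF^{(D)}$ has $c_1=0$}.

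\subsection{End of the proof of Theorem \ref{thm:A}}

The Hida family is smooth at $\sigma$. Restricting to a small disc gives an injection $\II\to\cO[[X]]$, with $\sigma$ at $X=0$. Since $\bz_1\ne0$, there is a largest $a$ such that $X^a$ divides every $\bz_m$ over this disc.

Iwasawa cohomology vanishes in degree $0$, so the global and local groups $H^1$ have no $X$-torsion. The classes $X^{-a}\bz_m$ are therefore well defined, and they satisfy Proposition \ref{prop:ES}. Their reductions $c_m$ modulo $X$ form a non-zero Euler system for $T$ with local condition $\cF^{(E)}$.

Suppose that $X^{-a}C$ vanishes at $\sigma$. Theorem \ref{thm:erl} gives $\Col(c_m^\theta)=0$ for all primitive $\theta$, and the norm relations extend this to all characters modulo $m$. As $\Col$ is injective, $(c_m)$ has local condition $\cF^{(D)}$.

Choose $m$ and $\theta$ with $c_m^\theta\ne0$. The $\theta$-components of the $c_{mm'}$, for $m'$ prime to $m$, form an Euler system for $T\otimes\theta^{-1}$ with local condition $\cF^{(D)}$ and non-zero first class. This twist satisfies (H3), because $\QQ(\mu_m)$ is linearly disjoint from the field cut out by $T$ and $\mu_{p^\infty}$. This is a contradiction.

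So $X^{-a}C$ has no zero at $\sigma$. If $L_p(\pi\times\sigma)\ne0$ it has no pole there either, since $X^{-a}C\bL=\Col(X^{-a}\bz_1)$ has none. Hence $\Col(c_1)$ is a non-zero multiple of $L_p(\pi\times\sigma)$. \qed

\subsection{Proof of Theorem \ref{thm:B}}

(1) By Theorem \ref{thm:A} we have $c_1\ne0$. So $\widetilde H^1_\Iw(\cF^{(E)})$ is torsion-free of rank one, and $\Col$ is injective on it. After inverting $p$ there is an exact sequence
\[ 0\to\frac{\widetilde H^1_\Iw(\cF^{(E)})}{\Lambda c_1}\xrightarrow{\ \Col\ }\frac{\Lambda}{L_p(\pi\times\sigma)}\to\widetilde H^2_\Iw(\cF^{(D)})\to\widetilde H^2_\Iw(\cF^{(E)}). \]
Together with \eqref{eq:bound}, this gives the torsion statement and the divisibility. If both inequalities on $\ell$ are strict, some $s\ge1$ is critical. The $L$-values there are non-zero, so $L_p(\pi\times\sigma)\neq0$ on every component.

(2) Put $V'=V(j)\otimes\chi$, and suppose first that $s\ge\frac12$. By temperedness the local $L$-factors have no poles at $s$. The factors $\gamma(s,\lambda\chi_p)^{-1}$ are non-zero by the eigenvalue condition. So $L_p(\pi\times\sigma)$ does not vanish at $j+\chi$.

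By (1), the specialisation of $\widetilde H^2_\Iw(\cF^{(D)})[1/p]$ at $j+\chi$ is zero. Since $\widetilde H^3_\Iw=0$ by (H3), this specialisation is the degree $2$ cohomology of the Selmer complex of $V'^*(1)$. By duality, the Selmer group of $V'$ with local condition $V_D^+$ at $p$ vanishes.

The quotient $V'/V_D^+$ has no $G_{\Qp}$-invariants, and its de Rham module equals its own $\operatorname{Fil}^0$. So its local $H^1_f$ is zero. Hence that Selmer group contains $H^1_f(\QQ,V')$, which therefore vanishes.

If $s<\frac12$, apply this argument to $V'^*(1)$. It is a critical twist for the pair $(\pi,\sigma\otimes(\chi_\pi\chi_\sigma)^{-1})$, which satisfies the same hypotheses, and its $L$-value is non-zero by the functional equation. As $V'$ is critical and irreducible, the Poitou--Tate formula gives $\dim H^1_f(\QQ,V')=\dim H^1_f(\QQ,V'^*(1))=0$. \qed

\end{document}
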